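\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\saw}[1]{\left(\!\!\left(#1\right)\!\!\right)}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Correction terms and the Casson--Gordon conjecture]{Correction terms, extremal Dedekind--Rademacher sums, and the Casson--Gordon conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jabuka, Robins and Wang expressed the correction terms of a lens space through Dedekind--Rademacher sums, and showed that at most $m$ correction terms of $L(m^2,q)$ vanish. We determine exactly when the Dedekind--Rademacher term in their formula is as small as possible at all multiples of $m$. This happens if and only if their bound is attained, that is, if and only if $L(m^2,q)$ is on Lisca's list. For odd $m$ this proves a conjecture of Casson and Gordon from 1974, formulated explicitly by Eisermann and Lamm. It follows that a topologically slice two-bridge knot of prime power determinant is ribbon, as is every topologically homotopy-ribbon two-bridge knot.
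\end{abstract}
\maketitle

\section{Introduction}

Let $p,q$ be coprime positive integers and let $qq'\equiv1\pmod p$. Write $\{x\}=x-\fl x$, and put $(\!(x)\!)=\{x\}-\frac12$ for $x\notin\Z$ and $(\!(x)\!)=0$ for $x\in\Z$. The Dedekind--Rademacher and Dedekind sums are
\[
\sigma(q,p;n)=\sum_{k \bmod p}\saw{\frac{kq+n}p}\saw{\frac kp},\qquad s(q,p)=\sigma(q,p;0).
\]
Let $s(q,p;n)$ be the first sum with $\{x\}-\frac12$ in place of $(\!(x)\!)$. The main theorem of Jabuka, Robins and Wang \cite[Theorem 1.2]{JRW} is the formula
\begin{equation}\label{JRW}
d(L(p,q),n)=2s(q,p;n)+s(q,p)-\frac1{2p}
\end{equation}
for the Heegaard Floer correction terms. They also prove that at most $m$ correction terms of $L(m^2,q)$ vanish \cite[Corollary 1.8]{JRW}.

Formula \eqref{JRW} is exact, and formulas for more general plumbed manifolds are known \cite{Nem,Khan}. We go beyond it by solving the extremal problem for the sum that it contains. Put
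\[
\rho(n)=4\bigl(\sigma(q,p;n)-s(q,p)\bigr).
\]
For $0<n<p$, the sums $s(q,p;n)$ and $\sigma(q,p;n)$ differ only in the terms $k\equiv0$ and $k\equiv-q'n$. So \eqref{JRW} gives
\begin{equation}\label{JRW2}
d(L(p,q),n)=d(L(p,q),0)-\frac np+\Bigl\{\frac{q'n}p\Bigr\}+\frac{\rho(n)-1}2\qquad(0<n<p).
\end{equation}
When $p=m^2$, the numbers $\rho(rm)$ with $0<r<m$ are odd integers (Lemma \ref{parity}). The problem is to decide when they all equal $\pm1$.

\subsection*{What was known}
Finite Fourier expansion gives
\[
\rho(n)=-\frac2p\sum_{j=1}^{p-1}\cot\frac{\pi j}p\,\cot\frac{\pi qj}p\,\sin^2\frac{\pi jn}p .
\]
Thus the $\rho(rm)$ are the Casson--Gordon signatures of $L(m^2,q)$ for the nontrivial characters of order dividing $m$ \cite{CG,EL}.

Call $(m,q)$ a \emph{Lisca pair} if one of $\pm q,\pm q'$ is congruent modulo $m^2$ to
\begin{itemize}
\item $km+1$, where $\gcd(k,m)\in\{1,2\}$; or
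\item $e(m+h)$, where $h=\pm1$ and $e$ is an odd positive divisor of $m+h$ or of $2m-h$.
\end{itemize}
For odd $m$ these are the Casson--Gordon families. (The fourth family listed in \cite{EL} consists, up to sign, of the inverses of the third.)

Casson and Gordon \cite{CG} proved that all $\rho(rm)$ equal $\pm1$ if the two-bridge knot $K(m^2,q)$ is ribbon. They checked by computer that, for odd $m\le105$, this condition holds only for their families. Eisermann and Lamm \cite{EL} stated the conjecture that this is so for every odd $m$, in the equivalent form of a question about Pick's formula. They verified it for $m<5000$, and they report partial results of Beck and Pfeifle. See also \cite[Conjecture 1.1]{Mil}.

Lisca \cite{Lis} used Donaldson's theorem to prove that $L(m^2,q)$ bounds a \emph{smooth} rational homology ball exactly for the Lisca pairs; see \cite[Remark 1.5]{BBL} for the case $\gcd(k,m)=2$. Greene \cite{Gre} showed that the correction terms give the same obstruction as Donaldson's theorem. These results do not decide the conjecture, which to our knowledge has remained open.

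\subsection*{What is new}
Let $\delta$ be the representative in $(-m,m)$ of $q'(m+1)+m^2$ modulo $2m$. Let $\langle x\rangle$ be the representative in $(-1,1]$ of $x$ modulo $2$.

\begin{theorem}\label{main}
Let $m\ge2$, $p=m^2$ and $\gcd(m,q)=1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\rho(rm)=\pm1$ for $0<r<m$.
\item[(ii)] For $0<r<m$, formula \eqref{JRW} reduces to
\[
d(L(m^2,q),rm)=d(L(m^2,q),0)-\frac rm+\Bigl\langle\frac{\delta r}m\Bigr\rangle .
\]
\item[(iii)] $(m,q)$ is a Lisca pair.
\item[(iv)] $L(m^2,q)$ bounds a topological rational homology ball with finite fundamental group.
\item[(v)] $L(m^2,q)$ bounds a smooth rational homology ball.
\item[(vi)] The bound of \cite{JRW} is attained: $m$ correction terms of $L(m^2,q)$ vanish.
\end{enumerate}
\end{theorem}

The new implication is (i)$\Rightarrow$(iii). It is the Casson--Gordon conjecture, extended to even $m$. Its proof, in Sections \ref{count}--\ref{large}, is elementary and self-contained, and uses no computer calculation. The other implications are known or routine, and are collected in Section \ref{rest}.

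\begin{corollary}\label{knots}
Let $K$ be a two-bridge knot.
\begin{enumerate}
\item[(a)] If $\det K$ is a prime power and $K$ is topologically slice, then $K$ is ribbon.
\item[(b)] If $K$ bounds a locally flat disc $D\subset B^4$ with $\pi_1(S^3\setminus K)\to\pi_1(B^4\setminus D)$ onto, then $K$ is ribbon.
\end{enumerate}
\end{corollary}

Miller \cite{Mil} pointed out that (a) would follow from the conjecture.

The proof reads (i) as a statement about the number of points of a plane lattice in squares of side $m$. A symmetry between two rectangles then shows that the lattice points in a certain row are almost equally spaced in \emph{both} coordinates, with errors of prescribed sign (Proposition \ref{row}). We classify such configurations with the three gap theorem.

\section{Counting lattice points}\label{count}

From now on $p=m^2$, and $q$ is regarded as a residue modulo $p$. Let
\[
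\Gamma=\{(X,Y)\in\Z^2: X\equiv qY \pmod p\}.
\]
The determinant of any two vectors of $\Gamma$ is a multiple of $p$. If one coordinate of a point of $\Gamma$ is divisible by $m$, or by $p$, then so is the other. For $(X,Y)\in\Z^2$ put
\[
F(X,Y)=4\sum_{(a,b)\in\Gamma/p\Z^2}\saw{\frac{a-X}p}\saw{\frac{b-Y}p}-4s(q,p).
\]
This function is even and $\Gamma$-periodic, and it vanishes on $\Gamma$. Substituting $(a,b)=(q(k+Y),k+Y)$ gives $F(X,Y)=\rho(qY-X)=\rho(X-qY)$. So (i) says that $F=\pm1$ on $m\Z^2\setminus\Gamma$.

Interchanging the coordinates replaces $q$ by $q'$ and preserves $F$. Reflecting one coordinate replaces $q$ by $-q$ and changes the sign of $F$. Hence (i), like (iii), is invariant under $q\mapsto\pm q,\pm q'$.

For a closed rectangle $R$, let $\wt R$ count the points of $\Gamma\cap R$, with weight $1$ in the interior, $\frac12$ on the open edges and $\frac14$ at the corners.

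\begin{lemma}\label{rect}
If $R=[X_0,X_1]\times[Y_0,Y_1]$ has integer corners and positive area, then
\[
\wt R=\frac{\area R}p+\frac{F(X_1,Y_1)-F(X_1,Y_0)-F(X_0,Y_1)+F(X_0,Y_0)}4 .
\]
\end{lemma}

\begin{proof}
Both sides are additive, so we may assume that $R$ is a unit square. Write $[\,\cdot\,]$ for the indicator of a statement. With congruences taken modulo $p$,
\begin{equation}\label{diff}
\saw{\frac{a-X-1}p}-\saw{\frac{a-X}p}=\frac{[a\equiv X]+[a\equiv X+1]}2-\frac1p .
\end{equation}
Multiply this by the same identity for $b,Y$ and sum over $\Gamma/p\Z^2$. Each of $a,b$ runs once through the residues modulo $p$, so the result is $\wt R-1/p$.
\end{proof}

Let $\eta$ be the representative in $(-m,m)$ of $q(m+1)+m^2$ modulo $2m$. The integers $\eta,\delta$ are odd, and are congruent to $q,q'$ modulo $m$. Moreover
\begin{equation}\label{inv}
\eta\delta\equiv1\pmod{2m}.
\end{equation}
For odd $m$ this follows from the previous sentence. For even $m$ it follows from $2m\mid m^2$. Replacing $q$ by $-q$ negates $\eta$ and $\delta$, and replacing $q$ by $q'$ interchanges them.

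\begin{lemma}\label{parity}
For $0<r<m$, the numbers $F(rm,0)=\rho(rm)$ and $F(0,rm)$ are integers, and
\[
F(rm,0)\equiv(-1)^{\fl{\delta r/m}},\qquad F(0,rm)\equiv(-1)^{\fl{\eta r/m}}\pmod4 .
\]
\end{lemma}

\begin{proof}
By \eqref{diff}, $\rho(n+1)-\rho(n)=2(\!(q'n/p)\!)+2(\!(q'(n+1)/p)\!)$. So for $0<n<p$,
\[
\rho(n)=4\sum_{l=1}^{n-1}\saw{\frac{q'l}p}+2\saw{\frac{q'n}p}\in\frac{2q'n^2}p-2n+1-2\Bigl\lfloor\frac{q'n}p\Bigr\rfloor+4\Z .
\]
For $n=rm$ this is congruent modulo $4$ to $1+2(q'r+mr+\fl{q'r/m})$, and hence to $1+2\fl{\delta r/m}$. The second congruence follows by interchanging the coordinates.
\end{proof}

\section{The lattice points in a row}

In this section and the next three we assume (i) and prove (iii). The congruences of Lemma \ref{parity} are then equalities.

Suppose first that $q\equiv\pm1\pmod m$. We may assume $q=km+1$. The points of $\Gamma$ in $[0,m]^2$ are the points $(Y,Y)$ with $m\mid kY$, so $\wt[0,m]^2=\gcd(k,m)-\frac12$. By Lemma \ref{rect} this weight is at most $\frac32$. Hence $\gcd(k,m)\le2$, and (iii) holds.

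From now on assume $q\not\equiv\pm1\pmod m$. Changing the sign of $q$ if necessary, write
\[
\eta=e>0,\qquad\delta=\eps f,\qquad f>0,\quad\eps=\pm1 .
\]
The integers $e,f$ are odd and prime to $m$, and $3\le e,f\le m-2$. Also $(em,m)\in\Gamma$. By \eqref{inv},
\begin{equation}\label{t}
ef=tm+\eps,\qquad t\text{ even},\qquad 2\le t<e .
\end{equation}
Replacing $q$ by $\eps q'$ interchanges $e$ and $f$, and preserves $\eps$ and $t$.

\begin{proposition}\label{row}
The open square $(0,m)\times(-m,0)$ contains exactly one point of $\Gamma$. The rectangle $[0,em]\times[0,m]$ contains exactly $e+1$ points of $\Gamma$. List the latter from left to right as $P_n=(X_n,Y_n)$, $0\le n\le e$, and let $k_n\in\{0,\dots,e\}$ be the rank of $P_n$ by height. Then
\begin{equation}\label{omega}
X_n=mn+\omega_n,\qquad eY_n=mk_n+\omega_n,
\end{equation}
where $\omega_0=\omega_e=0$ and
\begin{equation}\label{sign}
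0<|\omega_n|<e,\qquad\sgn\omega_n=\eps(-1)^{\fl{nt/e}}\qquad(0<n<e).
\end{equation}
\end{proposition}

\begin{proof}
For $0<n<m$ put $\theta_n=F(nm,0)=(-1)^{\fl{\delta n/m}}=\eps(-1)^{\fl{fn/m}}$. If $n<e$, then $|fn/m-nt/e|<1/m$, so $\theta_n=\eps(-1)^{\fl{nt/e}}$.

Since $(em,m)\in\Gamma$ and $F$ is even, we have $F(em,0)=F(0,m)=1$ and $F(nm,m)=F(|n-e|m,0)$. By \eqref{inv},
\[
\fl{\delta(n-e)/m}\equiv\fl{(\delta n-1)/m}=\fl{\delta n/m}\pmod 2 .
\]
Hence $F(nm,m)=\theta_n$ for $e<n<m$. Using $\fl{-x}=-1-\fl x$ for $x\notin\Z$, we also get $F(nm,m)=-\theta_n$ for $0<n<e$.

Let $\nu(n)$ be the number of points of $\Gamma$ in $(0,nm)\times(0,m)$. Clearly $\nu(m)=m-1$, with one point at each height. For $n<m$, the only points of $\Gamma$ on the boundary of $[0,nm]\times[0,m]$ are the origin and, if $n\ge e$, the point $(em,m)$. Lemma \ref{rect} therefore gives
\begin{equation}\label{nu}
\nu(n)=n-\frac{1+\theta_n}2\quad(0<n<e),\qquad\nu(n)=n-1\quad(e\le n\le m).
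\end{equation}
The first assertion follows from $\nu(m)-\nu(m-1)=1$ and the symmetry $P\mapsto(p,0)-P$. The second follows from $\nu(e)=e-1$.

List the points of $\Gamma$ in $(0,p)\times(0,m)$ from left to right as $(x_n,y_n)$, $1\le n<m$. For $n<e$ these are the points $P_n$. By \eqref{nu}, $|x_n-mn|<m$ for all $n$, and $x_n-mn$ has sign $\theta_n$ for $n<e$. Let $\alpha(Y)$ be the number of indices $1\le n<e$ with $y_n\le Y$.

Now compare the rectangles $R=[0,x_n]\times[0,m]$ and $R'=[0,em]\times[0,y_n]$. Evenness and periodicity give
\[
F(x_n,m)=F(em,y_n),\qquad F(x_n,0)=F(0,y_n),\qquad F(0,m)=F(em,0).
\]
By Lemma \ref{rect}, $\wt R-x_n/m=\wt R'-ey_n/m$. Counting directly,
\[
\wt R=n-\tfrac14+\tfrac12[n\ge e],\qquad\wt R'=\alpha(y_n)+\tfrac14-\tfrac12[n<e].
\]
It follows that
\[
x_n-mn=ey_n-m\alpha(y_n)\qquad(1\le n<m).
\]
For $n<e$ this is \eqref{omega}. It also shows that $eY-m\alpha(Y)<m$ for every integer $0\le Y<m$. So for $0<n<e$,
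\[
\omega_n=\bigl(e(y_n-1)-m\alpha(y_n-1)\bigr)+e-m<e .
\]
Finally, the symmetry $P\mapsto(em,m)-P$ gives $\omega_{e-n}=-\omega_n$, so $\omega_n>-e$.
\end{proof}

For example, $m=7$ and $q=31$ give $e=3$, $\eps=1$ and $t=2$. The points $P_n$ are $(0,0)$, $(8,5)$, $(13,2)$, $(21,7)$, with $\omega_1=1$ and $\omega_2=-1$.

\section{Two lemmas}

The first lemma is a form of the classical three gap theorem; see \cite{Sla}.

\begin{lemma}\label{gap}
Let $(a,b)\in\Gamma$ with $0<a,b<p$. Let $U=(U_1,U_2)$ and $V=(-V_1,V_2)$ be the lowest vectors of $\Gamma$ in $(0,a]\times(0,\infty)$ and in $[-a,0)\times(0,\infty)$ respectively. List the points of $\Gamma$ in $[0,a]\times[0,b]$ by height. Then the step from a point $(X,Y)$ to the next is $U$ if $X+U_1\le a$, is $V$ if $X\ge V_1$, and is $U+V$ otherwise. The same holds with the coordinates interchanged.
\end{lemma}

\begin{proof}
Let $Q=(X,Y)$ and let $Z=(Z_1,Z_2)$ be the step, so that $0<|Z_1|\le a$. Distinct points of $\Gamma$ in the strip $[0,a]\times\mathbb R$ have distinct heights.

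Suppose that $Q+U$ is in the strip and $Z\ne U$. Then $Z_2<U_2$, so $Z_1<0$. But then $U-Z\in(0,a]\times(0,U_2)$, contradicting the choice of $U$. The same argument applies to $V$.

If neither $Q+U$ nor $Q+V$ is in the strip, then $Q+U+V$ is, so $Z_2\le U_2+V_2$. If $Z_1>0$, then $Z_1<U_1$ and $Z_2>U_2$. Thus $Z-U\in[-a,0)\times(0,V_2]$, which forces $Z-U=V$. The case $Z_1<0$ is symmetric.
\end{proof}

\begin{lemma}\label{fourier}
Let $e\ge3$ be odd, and let $a_1,a_2,a_3,x$ be units modulo $e$. Suppose that
\[
\sum_{i=1}^3\saw{\frac{a_ik}e}=2\saw{\frac{xk}e}-\saw{\frac{2xk}e}\qquad\text{for all }k\in\Z .
\]
Then at least two of the $a_i$ are congruent to $x$ modulo $e$.
\end{lemma}

\begin{proof}
Rescaling $k$, we may assume $x=1$. Choose $0<b_i<e$ with $a_ib_i\equiv1\pmod e$. Multiply the identity by $\sin(2\pi k/e)$ and sum over $k$ modulo $e$. The standard formula $\sum_k(\!(k/e)\!)\sin(2\pi bk/e)=-\frac12\cot(\pi b/e)$ gives
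\[
\sum_{i=1}^3\cot\frac{\pi b_i}e=2\cot\frac\pi e-\cot\frac{\pi(e+1)}{2e}>2\cot\frac\pi e .
\]
If $b_i\ne1$, then $\cot(\pi b_i/e)\le\cot(2\pi/e)<\frac12\cot(\pi/e)$. So at least two of the $b_i$ equal $1$.
\end{proof}

\section{The case $\min(e,f)<m/2$}

By symmetry we may assume $e<m/2$. Put $g=\fl{m/e}\ge2$. Apply Lemma \ref{gap} to $P_0,\dots,P_e$, listed by height, and put $W=U+V$. If a step goes from $P_n$ to $P_{n'}$, call $n$ its \emph{source} and $n'$ its \emph{target}.

Let $B$ and $C$ be the numbers of steps $W$ and $V$, and put $N=B+C+1$. By Lemma \ref{gap}, the sources $0,\dots,e-1$ are, in increasing order, those of $U$, then those of $W$, then those of $V$. The symmetry $P\mapsto P_e-P$ exchanges the sources and targets of each kind of step. So the targets are
\begin{equation}\label{targets}
1,\dots,C\ \text{ for }V,\qquad C+1,\dots,N-1\ \text{ for }W,\qquad N,\dots,e\ \text{ for }U .
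\end{equation}
Each kind of step preserves the order of the indices. The first step is $U=P_N$, and $N<e$ because $P_e$ is the highest point. Also
\begin{equation}\label{period}
\omega_{n+N}=\omega_n+\omega_N\qquad(0\le n\le e-N).
\end{equation}

By \eqref{omega}, a step $Z$ changes $\omega$ by $eZ_2-m$. Since $|\omega_n|<e$ for all $n$, we obtain three facts.
\begin{itemize}
\item $\omega_N=eU_2-m$ and $U_2\in\{g,g+1\}$.
\item Every step that occurs has $g-1\le Z_2\le g+2$.
\item At the target of a step $Z$, we have $\omega<0$ if $Z_2=g-1$, and $\omega>0$ if $Z_2=g+2$.
\end{itemize}
The changes of $\omega$ add up to zero and $\omega_N\ne0$, so at least one of $V,W$ occurs.

\subsection{If only one of $V,W$ occurs, then (iii) holds}
Call this step $Z$. It occurs $N-1$ times, and it takes $P_n$ to $P_{n+N-e}$. Put $h=U_2-Z_2$. Summing the changes of $\omega$ gives $e\omega_N-(N-1)he=0$, that is, $\omega_N=h(N-1)$. So $|h|\in\{1,2\}$. By induction on the height,
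\[
n\equiv Nk_n\pmod e,\qquad\omega_n=h(n-k_n).
\]
For $0<k_n<e$ we have $0<n<e$ and $\omega_n\ne0$. Hence $N$ and $N-1$ are units modulo $e$.

For distinct $n,k\in\{1,\dots,e-1\}$ we have the elementary identities
\[
\frac{\sgn(n-k)}2=\saw{\frac ne}-\saw{\frac ke}-\saw{\frac{n-k}e},\qquad
\frac{(-1)^{\fl{nt/e}}}2=\saw{\frac{nt}e}-2\saw{\frac{nt}{2e}} .
\]
Put $\lambda=\sgn h$ and $x=-\eps Nt/2$, which is an integer prime to $e$. By these identities, \eqref{sign} gives the hypothesis of Lemma \ref{fourier} for
\[
(a_1,a_2,a_3)=(\lambda N,\,-\lambda,\,\lambda(1-N)).
\]
Work modulo $e$. From \eqref{t} and $eU_2-m=h(N-1)$ we get
\[
2mx\equiv N,\qquad m\equiv h(1-N).
\]
Lemma \ref{fourier} leaves three possibilities.
\begin{itemize}
\item $a_2\equiv a_3\equiv x$. Then $N=2$, $m\equiv-h$ and $2|h|\equiv2$. So $|h|=1$ and $e\mid m+h$.
\item $a_1\equiv a_3\equiv x$. Then $2N\equiv1$, $2m\equiv h$ and $|h|N\equiv N$. So $|h|=1$ and $e\mid 2m-h$.
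\item $a_1\equiv a_2\equiv x$. Then $N=e-1$, $m\equiv2h$ and $4|h|\equiv1$. If $|h|=2$, then $e=7$ and $|\omega_N|=10>e$, which is impossible. So $|h|=1$, $e=3$ and $e\mid m+h$.
\end{itemize}
Finally, $U-Z=(e(m+h),h)$ lies in $\Gamma$. Hence $hq\equiv e(m+h)\pmod{m^2}$, and $(m,q)$ is a Lisca pair.

\subsection{The steps $V$ and $W$ cannot both occur}
Suppose that $B,C\ge1$. We have $U_2\ne V_2$, since otherwise $p$ would divide $U_1+V_1\le2em<p$. Also $V_2\ge g-1$, $U_2\ge g$ and $U_2+V_2\le g+2$. These conditions leave only
\[
(g,U_2,V_2)=(3,3,2),\quad(2,3,1),\quad(2,2,1).
\]
In each case $V_2=g-1$. So $\omega_1,\dots,\omega_C<0$ by \eqref{targets}, and therefore $\eps=-1$.

\smallskip
\emph{Claim: $\omega_{C+1}>0$.} In the first two cases this holds because $W_2=g+2$. In the third case, $V$ changes the index by $C+1-e$ and changes $\omega$ by $e-m$. So
\[
P^*:=P_e+V=(Cm+e,\,m+1).
\]
Suppose that $\omega_{C+1}<0$, and write $P_{C+1}-P^*=(a,-b)$. Then $a=m-e+\omega_{C+1}$, so $0<a<m-e$. Also $0<b\le m$. The function $\chi(X,Y)=(bX+aY)/p$ takes integer values on $\Gamma$, and
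\[
\chi(P^*)\le\frac{m(Cm+e)+(m-e-1)(m+1)}{m^2}=C+1-\frac{e+1}{m^2}.
\]
For $1\le n\le C$, both coordinates of $P_n$ are positive and smaller than those of $P^*$. Hence $0<\chi(P_n)<\chi(P^*)\le C$. So two of $P_1,\dots,P_C$ lie on a line parallel to $(a,-b)$. All points of $\Gamma$ on the segment joining them are among $P_1,\dots,P_C$, and two adjacent ones differ in abscissa by at most $a<m-e$. But $X_j-X_i>m-e$ for $1\le i<j\le C$, because $\omega_i,\omega_j\in(-e,0)$. This contradiction proves the claim.

\smallskip
By \eqref{sign}, for $0<n<e$ we have $\omega_n<0$ exactly when the residue of $nt$ modulo $2e$ lies in $(0,e)$. Since $t<e$, the claim gives
\begin{equation}\label{C}
Ct<e<(C+1)t .
\end{equation}
Summing the heights of the steps gives $m=eU_2+j$, where $j=BV_2+C(V_2-U_2)$. By \eqref{t}, $jt$ is even and congruent to $1$ modulo $e$. Thus
\begin{equation}\label{j}
jt\equiv e+1\pmod{2e}.
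\end{equation}

\emph{Case $(3,3,2)$.} Here $\omega_{C+1},\dots,\omega_{N-1}>0$ and $\omega_N<0$. So $B+C=\fl{2e/t}\in\{2C,2C+1\}$, and $j=2B-C\in\{C,C+2\}$. But \eqref{C} gives $0<Ct<e$ and $e+1<(C+2)t<3e$. This contradicts \eqref{j}.

\smallskip
\emph{Case $(2,3,1)$.} Here $\omega_N=3e-m=-j=2C-B$ is positive and less than $2C$. So $0<-jt<2e$, and \eqref{j} gives $-jt=e-1$. By \eqref{C} we get $-j=C$, so $B=C$ and $N=2C+1$. Then $Nt=2e+t-2\in[2e,3e)$, so $\omega_N<0$ by \eqref{sign}. This is a contradiction.

\smallskip
\emph{Case $(2,2,1)$.} Here $j=B-C$, $N=j+2C+1$ and $\omega_N<0$. By \eqref{period}, $\omega_{N+i}<0$ for $0\le i\le\min(C,e-N)$. As $\omega_e=0$, it follows that $N+C<e$ and that $\omega_N,\dots,\omega_{N+C}$ are all negative. Therefore the residue of $Nt$ modulo $2e$ lies in $(0,y)$, where $y=e-Ct$. On the other hand, \eqref{j} gives
\[
Nt\equiv e+1+(2C+1)t\equiv e+1+t-2y\pmod{2e}.
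\]
Since $0<y<t<e$ and $e\ge t+y$, we have $y<e+1+t-2y<2e$. This is again a contradiction.

\section{The case $e,f>m/2$}\label{large}

This is the only remaining case, since $e,f\ge3$ are prime to $m$. By \eqref{t} we now have $e/2<t<e$. So $\sgn\omega_1=\eps$ and $\sgn\omega_2=-\eps$, and no three consecutive $\omega_n$ have the same sign. Let $v=(v_1,-v_2)$ be the unique point of $\Gamma$ in $(0,m)\times(-m,0)$.

\subsection{The sign $\eps=1$ is impossible}
In this subsection only, divide all coordinates by $m$. Lemma \ref{parity} gives
\[
F(\pm1,0)=F(0,\pm1)=1,\qquad F(\pm2,0)=F(0,\pm2)=-1 .
\]
Since $|F|\le1$ at integer points, Lemma \ref{rect} gives
\begin{gather}
\wt\,[0,2]^2\le\tfrac{19}4,\qquad\wt\bigl([0,2]\times[-2,0]\bigr)\le\tfrac{15}4,\label{upper}\\
\wt\bigl([0,2]\times[-1,0]\bigr)\ge\tfrac74,\qquad\wt\bigl([0,1]\times[-2,0]\bigr)\ge\tfrac74 .\label{lower}
\end{gather}

Because $\omega_1>0>\omega_2$, the square $(0,1)^2$ contains no lattice point, and $P_1,P_2\in(1,2)\times(0,1)$. Thus $\pm v$ are the only nonzero lattice vectors in $(-1,1)^2$, and $P_2=P_1+v$. Interchanging the coordinates shows that $(0,1)\times(1,2)$ also contains two lattice points, and these too differ by $v$.

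By \eqref{upper}, these four are all the lattice points in $(0,2)^2$. The point $P_1-v$ lies in $(0,2)^2$, so it belongs to the second pair. Hence all four points lie in $P_1+\Z v$. It follows that $v,2v,3v$ lie in $(0,2)\times(-2,0)$. By \eqref{upper}, there are no other lattice points in that square.

Since $q\not\equiv-1\pmod m$, the only lattice points on the boundary of either rectangle in \eqref{lower} are the origin and possibly the opposite corner. So the interior of each contains at least two of $v,2v,3v$, and by convexity it contains $2v$. Then $2v\in(0,1)\times(-1,0)$, contradicting the uniqueness of $v$.

\subsection{If $\eps=-1$, then (iii) holds}
Now $u=(u_1,u_2)=P_1$ is the unique point of $\Gamma$ in $(0,m)^2$. The number $u_1v_2+u_2v_1$ is a multiple of $m^2$ in $(0,2m^2)$, so it equals $m^2$.

Call $P_n-P_{n-1}$ the $n$th step. By Lemma \ref{gap} with the coordinates interchanged, the step from a point of height $Y$ is $u$ if $Y+u_2\le m$, is $v$ if $Y\ge v_2$, and is $w=u+v$ otherwise. These steps change $\omega$ by
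\[
u_1-m<0,\qquad v_1-m<0,\qquad u_1+v_1-m
\]
respectively. The first step is $u$, and by symmetry so is the last. The second step increases $\omega$, so it is $w$. This gives
\[
m/2<u_2<v_2 .
\]
After a step $u$ the height is at least $u_2$. After $v$ it is at most $m-v_2$, and after $w$ it is less than $u_2$. Consequently
\begin{equation}\label{rules}
u\text{ is never followed by }u,\quad v\text{ is always followed by }u,\quad w\text{ is never followed by }v.
\end{equation}

Replacing $q$ by $-q'$ rotates $\Gamma$ through a right angle. This interchanges $e$ and $f$, and replaces $(u_1,u_2,v_1,v_2)$ by $(v_2,v_1,u_2,u_1)$. Hence we also have $v_1<u_1$, and so
\[
(2u_1+v_1)(2v_2+u_2)>4(u_1v_2+u_2v_1)=4m^2 .
\]
Rotating if necessary, we may assume $2u_1+v_1>2m$. In other words, $w$ increases $\omega$ by more than $u$ decreases it.

Suppose that two steps $w$ meet at $P_n$. By \eqref{rules}, the step before this pair and the step after it are each $u$ or $w$. So $\omega_{n-2},\omega_{n-1}$ are both less than $\omega_n$, and $\omega_{n+1},\omega_{n+2}$ are both greater. Whatever the sign of $\omega_n$, we get three consecutive terms of the same sign, which is impossible. Thus $w$ is always followed by $u$, and by \eqref{rules} every odd-numbered step is $u$.

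It follows that every $n$ with $\omega_{n-1}<0<\omega_n$ is even. By \eqref{sign}, these $n$ are the numbers $\lceil ie/t\rceil$ for $i=1,3,\dots,t-1$. The first is $2$ and the last is $e-1$. Their $t/2-1$ consecutive differences lie in $\{\fl{2e/t},\lceil2e/t\rceil\}\subset\{2,3,4\}$. Being even, they all equal $2$ or all equal $4$. Hence
\[
e=t+1\qquad\text{or}\qquad e=2t-1 .
\]
If $e=2t-1$, then $tm\equiv1$ gives $m\equiv2\pmod e$. So $e=m-2$, and \eqref{t} gives $f=t+1$. Rotating once more if necessary, we may therefore assume $e=t+1$. We will not use the inequality $2u_1+v_1>2m$ again.

With $e=t+1$, equation \eqref{t} gives $e\mid m+1$, and \eqref{sign} gives $\sgn\omega_n=(-1)^n$ for $0<n<e$. The even-numbered steps increase $\omega$, so they are $w$. The odd-numbered steps decrease $\omega$, so they are $u$ by \eqref{rules}. Thus
\[
(em,m)=eu+\tfrac{e-1}2\,v .
\]
Applying $(X,Y)\mapsto v_2X+v_1Y$ gives $v_1=e(m-v_2)$. Since $0<v_1<m<2e$, we conclude that $v=(e,1-m)$. So $e\equiv q(1-m)$, that is, $q\equiv e(m+1)\pmod{m^2}$. As $e$ is an odd divisor of $m+1$, $(m,q)$ is a Lisca pair.

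This completes the proof of (i)$\Rightarrow$(iii). \qed

\section{The remaining implications}\label{rest}

\emph{(i)$\Leftrightarrow$(ii).} By \eqref{JRW2},
\[
d(L(m^2,q),rm)-d(L(m^2,q),0)+\frac rm=\Bigl\{\frac{\delta r}m\Bigr\}+\frac{\rho(rm)-1}2 .
\]
By Lemma \ref{parity}, the right side is congruent to $\delta r/m$ modulo $2$. It lies in $(-1,1]$ exactly when $\rho(rm)=\pm1$.

\smallskip
\emph{(iii)$\Rightarrow$(iv) and (v).} By \cite[Theorem 1.3]{BBL}, which builds on work of Lisca and Rasmussen, the lens space of a Lisca pair is obtained by integral surgery on a knot in $S^1\times S^2$. It therefore bounds a smooth rational homology ball with one handle of each index $0,1,2$. Such a ball has finite cyclic fundamental group.

\smallskip
\emph{(iv)$\Rightarrow$(i).} This is the argument of Casson and Gordon \cite{CG}. Let $M$ be the ball and $L=\partial M$. The kernel of $H_1(L)\to H_1(M)$ has order $m$. So every nontrivial character $\psi$ of $H_1(L)$ of order dividing $m$ extends to $H_1(M)$.

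Take homology with coefficients in $\mathbb C$ twisted by this extension. Then $L$ is acyclic. Also $H_0(M)=H_1(M)=0$, since $\psi$ is nontrivial and $\pi_1M$ is finite. By duality $H_3(M)=H_4(M)=0$, so the Euler characteristic gives $\dim H_2(M)=1$. The twisted signature of $M$ is thus $\pm1$, while its ordinary signature is $0$. Up to sign, their difference is the Casson--Gordon signature of $(L,\psi)$. This remains true for topological $M$ by \cite[\S14B]{Wall}.

\smallskip
\emph{(v)$\Rightarrow$(vi).} The $m$ spin$^c$ structures that extend over the ball have vanishing correction terms \cite{OS1}.

\smallskip
\emph{(vi)$\Rightarrow$(iii).} We recall Greene's argument \cite{Gre}, which works for either parity of $m$. Take $0<q<m^2$. Let $\Lambda$ be the positive definite linear lattice of $m^2/q$, of rank $\ell$. Let $\Lambda'\subset\Lambda^*$ be its unique overlattice of index $m$, which is unimodular. Up to an overall sign, the correction terms are the minima of $(\xi^2-\ell)/4$ over the classes of characteristic covectors $\xi$ modulo $2\Lambda$ \cite{OS2}.

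The proof of \cite[Corollary 1.8]{JRW} shows that the labels of the vanishing correction terms are congruent modulo $m$. Under (vi), their classes therefore fill a coset $\xi_0+2\Lambda'$, on which $\xi^2\in\ell+8\Z_{\ge0}$. Expanding $(\xi_0+2x)^2$ for $x\in\Lambda'$ shows that this coset is the set of characteristic vectors of $\Lambda'$. None of them has norm less than $\ell$, so $\Lambda'\cong\Z^\ell$ by Elkies' theorem \cite{Elk}.

The same holds for $m^2/(m^2-q)$. So both linear lattices embed in standard lattices of their own rank. Lisca's classification derives (iii) from exactly these two embeddings \cite{Lis}, \cite[Remark 1.5]{BBL}. This completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{knots}]
We may assume that $K$ is nontrivial. In both cases $\det K$ is an odd square, so the double branched cover of $K$ is some $L(m^2,q)$ with $m\ge3$.

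In case (a), every nontrivial character of order dividing $m$ has prime power order. The slicing obstruction of Casson and Gordon, which holds for locally flat discs, says that the signatures of these characters are $\pm1$ \cite{CG,Mil}. This is (i).

In case (b), the double cover of $B^4$ branched along $D$ is a rational homology ball. Its fundamental group is a quotient of $\pi_1L(m^2,q)$, so (iv) holds.

In both cases $(m,q)$ is a Lisca pair by Theorem \ref{main}. The corresponding knots are ribbon \cite{Lis}.
\end{proof}

\end{document}
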